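\documentclass[a4paper,twoside]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{openprob}[thm]{Open problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\dhat}{\hat d}
\newcommand{\muhat}{\hat\mu}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Poincar\'e inequalities on manifolds\\ of arbitrary Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}.
Let $n\ge3$ and let $Q>n$ be any real number. We show that $\R^n$, and every
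closed connected smooth $n$-manifold, carries a geodesic metric which induces
the given topology, is Ahlfors $Q$-regular and supports a $1$-Poincar\'e
inequality. Lipschitz functions on these spaces are a.e.\ differentiable with
respect to a single coordinate. Together with a theorem of Bonk and Kleiner for
$n=2$, this determines all possible dimensions of Loewner spheres. The metrics
are built from a volume-preserving flow whose trajectories merge and branch at
all scales.

\bigskip
\noindent
\emph{Key words and phrases}:
Ahlfors regular, analytic dimension, Hausdorff dimension, Loewner space,
metric manifold, Poincar\'e inequality, shear, upper gradient.
}

\section{Introduction}

The purpose of this paper is to determine which Hausdorff dimensions a manifold
can have if it is to satisfy the two standard hypotheses of first-order analysis
on metric spaces, the doubling property and a Poincar\'e inequality. We require
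doubling in its most rigid form, Ahlfors regularity. It turns out that from
topological dimension three on, only the trivial restriction remains.

Sobolev spaces, quasiconformal mappings and nonlinear potential theory have all
been developed under these two hypotheses, see Bj\"orn--Bj\"orn~\cite{BBbook}
and Heinonen--Koskela--Shanmugalingam--Tyson~\cite{HKST}.
Bj\"orn--Bj\"orn~\cite[Propositions~3.3 and~3.6, Theorem~4.1]{BB} showed that
both hypotheses pass from a noncomplete space to its completion, and that
Newtonian functions extend to the completion. The scope of the theory, with or
without completeness, is therefore decided by the supply of complete examples.
Among manifolds this supply has been small.

\begin{deff}\label{def-main}
A Borel measure $\mu$ on a metric space $X$ is \emph{Ahlfors $Q$-regular} if
$\mu(B(x,r))$ is comparable to $r^Q$, uniformly for $x\in X$ and $0<r<2\diam X$.
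The space supports a \emph{$p$-Poincar\'e inequality} if there are $C$ and
$\la\ge1$ such that
\begin{equation}\label{eq-PI}
  \fint_B|u-u_B|\,d\mu\le Cr\biggl(\fint_{\la B}g^p\,d\mu\biggr)^{1/p}
\end{equation}
for every ball $B=B(x,r)$, every integrable $u$ on $\la B$ and every upper
gradient $g$ of $u$. Here $u_B=\fint_Bu\,d\mu$ is the mean value of $u$ on $B$.
\end{deff}

An Ahlfors $Q$-regular measure is comparable to the $Q$-dimensional Hausdorff
measure, so the space has Hausdorff dimension $Q$. The case $p=1$ of
\eqref{eq-PI} implies all the others. By Cheeger~\cite{Cheeger}, Lipschitz
functions on a doubling space with a Poincar\'e inequality are a.e.\
differentiable with respect to finitely many coordinate functions. The number of
coordinates needed is the \emph{analytic dimension}, see
Section~\ref{sect-prelim}. Our main result is the following.

\begin{thm}\label{thm-main}
Let $n\ge3$ and let $Q>n$ be real. Let $M$ be either $\R^n$ or a closed
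connected smooth $n$-manifold. Then there are a proper geodesic metric on $M$,
inducing the topology of $M$, and a Borel measure $\mu$ such that
\begin{enumerate}
\item[\textup{(a)}] $\mu$ is Ahlfors $Q$-regular\/\textup{;}
\item[\textup{(b)}] $M$ supports a $1$-Poincar\'e inequality\/\textup{;}
\item[\textup{(c)}] $M$ has analytic dimension one.
\end{enumerate}
For $M=\R^n$, the measure is the Lebesgue measure, and every ball is
contractible within a fixed dilate of itself.
\end{thm}

Two kinds of Ahlfors regular manifolds with Poincar\'e inequalities are
classical. Semmes~\cite{Semmes} proved the $1$-Poincar\'e inequality on linearly
locally contractible $n$-manifolds which are Ahlfors $n$-regular, so there $Q=n$.
Equiregular sub-Riemannian manifolds, for which the inequality is due to
Jerison~\cite{Jerison}, have integer dimension $Q\le1+\frac12n(n-1)$. For $n=3$
these classes give only $Q=3$ and $Q=4$.

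The first Ahlfors regular examples of noninteger dimension are due to
Bourdon--Pajot~\cite{BP} and Laakso~\cite{Laakso}. They have topological
dimension one, as do the planar carpets of Cheeger--Eriksson-Bique~\cite{CEB}.
Building on the inverse limits of Cheeger--Kleiner~\cite{CK},
Kleiner--Schioppa~\cite{KS} obtained examples with analytic dimension one and
arbitrary topological dimension, as limits of branched cube complexes. We know of
no earlier manifold satisfying (a) and (b) with $Q$ noninteger, or with
$Q>1+\frac12n(n-1)$, and of none with $n\ge2$ satisfying (a)--(c).

For surfaces the situation is rigid. Bonk--Kleiner~\cite[Theorem~1.2]{BK} proved
that an Ahlfors $Q$-regular $Q$-Loewner metric on the $2$-sphere must have
$Q=2$. (The Loewner property is recalled in Section~\ref{sect-prelim}.)
Theorem~\ref{thm-main} settles all the remaining dimensions.

\begin{cor}\label{cor-spheres}
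Let $n\ge2$ and $Q>1$. The sphere $S^n$ carries an Ahlfors $Q$-regular
$Q$-Loewner metric, inducing the usual topology, if and only if $Q=n$ or
$Q>n\ge3$.
\end{cor}

The idea of the construction is as follows. We regard $\R^n$ as space-time
$\R\times\R^{n-1}$, equipped with a rough volume-preserving flow. Balls of radius
$3^{-k}$ are tubes of duration $3^{-k}$ and width $L^{-k}$ which follow the
flow, where $L>3$ is determined by $Q$. If the trajectories were disjoint, then
nonconstant functions could be constant along each of them, and no Poincar\'e
inequality would hold. We therefore let infinite cascades of shears, at smaller
and smaller scales, accumulate at a dense set of times. At such times the
trajectories merge and then separate again. The main estimate,
Proposition~\ref{prop-osc}, says that this merging mixes volume at a definite
rate.

The merging points play the role of the wormholes in Laakso~\cite{Laakso}, but
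they leave the topology unchanged. Creating nonuniqueness of trajectories by a
cascade of mixing steps is an idea from the theory of transport equations, going
back to Aizenman~\cite{Aizenman} and Depauw~\cite{Depauw}. Alternating sawtooth
shears were used for anomalous dissipation by Elgindi--Liss~\cite{EL}, see also
Armstrong--Vicol~\cite{AV} for a flow which is active at all scales. The
bookkeeping of short segments in Lemma~\ref{lem-mix} is modelled on the growth
lemmas of hyperbolic dynamics, see Chernov--Markarian~\cite{CM}. No results from
these works are used in the proofs.

Section~\ref{sect-shears} contains the mixing estimate. The flow and the metric
are defined in Section~\ref{sect-metric}. Theorem~\ref{thm-main} is proved for
$\R^n$ in Section~\ref{sect-PI}, and for closed manifolds in
Section~\ref{sect-closed}.

\section{Upper gradients and Poincar\'e inequalities}\label{sect-prelim}

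Balls are open and $\la B(x,r)=B(x,\la r)$. We write $a\lesssim b$ if $a\le Cb$,
where $C$ depends only on $n$, $Q$ and, in Section~\ref{sect-closed}, on the
manifold. We write $a\simeq b$ if $a\lesssim b\lesssim a$.

A Borel function $g:X\to[0,\infty]$ is an \emph{upper gradient} of $u$ if
$|u(x)-u(y)|\le\int_\gamma g\,ds$ for every rectifiable curve $\gamma$ joining
two points $x$ and $y$, see Heinonen--Koskela~\cite{HK}. For Lipschitz $u$ we
denote its Lipschitz constant by $\|u\|_{\Lip}$ and set
\[
  \Lip u(x)=\limsup_{r\to0}\sup_{y\in B(x,r)}\frac{|u(y)-u(x)|}{r}.
\]

A Lipschitz function $\varphi:X\to\R$ is a \emph{one-dimensional chart} on a
measurable set $U$ if for every Lipschitz $u$ and a.e.\ $x\in U$ there is a
unique $a\in\R$ such that
\[
  u(y)-u(x)=a(\varphi(y)-\varphi(x))+o(d(x,y)),\quad\text{as }y\to x.
\]
The space has \emph{analytic dimension one} if it is covered, up to a null set,
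by countably many such sets $U$.

An Ahlfors $Q$-regular space is \emph{$Q$-Loewner} if the $Q$-modulus of the
curves joining two disjoint nondegenerate continua $E$ and $F$ is bounded from
below by a positive decreasing function of
$\dist(E,F)/\min\{\diam E,\diam F\}$.

Ahlfors regularity, Poincar\'e inequalities and the analytic dimension are
invariant under bi-Lipschitz changes of the metric. We need the following known
results.

\begin{thm}\label{thm-known}
Let $X$ be complete and let $\mu$ be Ahlfors $Q$-regular, $Q>1$.
\begin{enumerate}
\item[\textup{(a)}] \textup{(Keith~\cite[Theorem~2]{Keith})}
If there are $C$ and $\la$ such that
\[
  \int_B|u-u_B|\,d\mu\le Cr\int_{\la B}\Lip u\,d\mu
\]
for all balls $B=B(x,r)$ and all Lipschitz $u$, then $X$ supports a
$1$-Poincar\'e inequality.
\item[\textup{(b)}] \textup{(\cite[Theorem~8.3.2]{HKST} and
\cite[Theorem~5.7]{HK})}
If $X$ supports a $1$-Poincar\'e inequality, then its inner metric is geodesic
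and bi-Lipschitz equivalent to the given one, and $X$ is $Q$-Loewner.
\item[\textup{(c)}] \textup{(Li--Shanmugalingam~\cite{LS})}
Assume that $X$ is unbounded and supports a $1$-Poincar\'e inequality. Fix
$o\in X$ and let $\langle x\rangle=1+d(x,o)$. Then the one-point
compactification of $X$ has a metric $\dhat$ satisfying
\begin{equation}\label{eq-sph}
  \dhat(x,y)\simeq\frac{d(x,y)}{\langle x\rangle\langle y\rangle}
  \quad\text{and}\quad
  \dhat(x,\infty)\simeq\frac1{\langle x\rangle},
\end{equation}
for which the measure $d\muhat=\langle x\rangle^{-2Q}\,d\mu$ is Ahlfors
$Q$-regular and supports a $1$-Poincar\'e inequality.
\end{enumerate}
\end{thm}

In \cite{LS}, the space is also assumed to be annularly quasiconvex. In the
situation of (c) this is automatic, by Korte~\cite[Theorem~3.3]{Korte}.

\section{Cascades of shears}\label{sect-shears}

\emph{From now on, $n\ge3$ and $Q>n$ are fixed.}

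\medskip

Let $m=n-1\ge2$, $L=3^{(Q-1)/m}$, and for $k\in\Z$ let $\tau_k=3^{-k}$ and
$\ell_k=L^{-k}$. Then $L>3$,
\begin{equation}\label{eq-scales}
  \tau_k\ell_k^m=\tau_k^Q\quad\text{and}\quad
  \sum_{j>k}\ell_j\le\tfrac12\ell_k.
\end{equation}
We equip $\R^m$ with the maximum norm and denote its standard basis by
$e_1,\dots,e_m$. Cubes have sides parallel to the axes, and $|E|$ is the
Lebesgue measure of $E$. Three constants are now fixed, in this order:
\begin{equation}\label{eq-constants}
\begin{gathered}
  C_0=1+2(m+1)(2L^{2m-2})^m,\qquad
  \text{an integer $N$ with }2^N\ge2C_0,\\
  A=40(m+1)L^4(8L^{N+2m})^{m+1}.
\end{gathered}
\end{equation}

Let $f(s)=\dist(s,2\Z)$. For $j\in\Z$, let $\iota(j)\in\{1,\dots,m\}$ be
congruent to $\lfloor j/2\rfloor$ modulo $m$. Since $m\ge2$, we have
$\iota(j+2)\ne\iota(j)$. For $\theta\in\R$ define the \emph{shear}
\[
  h_j^\theta(z)=z+\theta\ell_j\,f(Az_{\iota(j+2)}/\ell_j)\,e_{\iota(j)},
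  \quad z\in\R^m.
\]
It preserves the Lebesgue measure, and
$h_j^\theta\circ h_j^{\theta'}=h_j^{\theta+\theta'}$. If $|\theta|\le1$, then
$h_j^\theta$ is $(1+A)$-Lipschitz and moves each point by at most $\ell_j$. Hence
the \emph{cascade}
\[
  \Phi_j=\lim_{i\to\infty}h_{j+2i}^1\circ\dots\circ h_{j+2}^1\circ h_j^1
\]
exists as a uniform limit. It is continuous and measure-preserving, that is,
$|\Phi_j^{-1}(E)|=|E|$ for all Borel sets $E$.

Although $\Phi_j$ is a limit of homeomorphisms, it acts on Lipschitz densities
almost as a convolution. Let $K_j$ be the distribution of
\begin{equation}\label{eq-K}
  \sum_{i=0}^\infty\theta_i\ell_{j+2i}\,e_{\iota(j+2i)},
\end{equation}
where the $\theta_i$ are independent and uniformly distributed in $[0,1]$.

\begin{lem}\label{lem-mix}
Let $\psi\ge0$ be a Lipschitz function with compact support in $\R^m$. Then the
image of the measure $\psi\,dz$ under $\Phi_j$ has a density which differs from
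$K_j*\psi$ by at most $10L^4\ell_j\|\psi\|_{\Lip}/A$ a.e.
\end{lem}

\begin{proof}
For $i\ge0$ write $\rho_i=\ell_{j+2i}$, $c_i=\iota(j+2i)$ and $H_i=h^1_{j+2i}$,
and let $G=\|\psi\|_{\Lip}$. Set $\psi_0=\bar\psi_0=\psi$ and
\[
  \psi_{i+1}=\psi_i\circ H_i^{-1},\qquad
  \bar\psi_{i+1}(z)=\int_0^1\bar\psi_i(z-\theta\rho_ie_{c_i})\,d\theta.
\]
All the $\bar\psi_i$ are $G$-Lipschitz. The errors $E_i=\psi_i-\bar\psi_i$ satisfy
\[
  E_{i+1}=E_i\circ H_i^{-1}+R_i,\quad\text{where }
  R_i=\bar\psi_i\circ H_i^{-1}-\bar\psi_{i+1}.
\]

An \emph{$i$-segment} of length $l$ is a set $S=\{z+s\xi:0\le s\le l\}$ with
$|\xi|=\xi_{c_i}=1$. Integrals over $S$ are taken with respect to $ds$. We shall
find $\alpha_i$ and $\beta_i$ such that
\begin{equation}\label{eq-seg}
  \biggl|\int_SE_i\biggr|\le\alpha_il+\beta_i
  \quad\text{for every $i$-segment $S$ of length $l$,}
\end{equation}
starting with $\alpha_0=\beta_0=0$.

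Assume \eqref{eq-seg} and let $S$ be an $(i+1)$-segment of length $l$ and
direction $\xi$. The hyperplanes $z_{c_{i+1}}\in(\rho_i/A)\Z$ cut $S$ into at
most $Al/\rho_i+2$ pieces. All but at most two of them are \emph{full}, by which
we mean of length $\rho_i/A$.

On a piece $S'$ of length $l'$, the map $H_i^{-1}$ is affine and takes the
direction $\xi$ to $\xi\pm Ae_{c_i}$. The $c_i$th coordinate of this vector has
absolute value $q\ge A-1$, while the others have absolute value at most one. So
$H_i^{-1}(S')$ is an $i$-segment of length $ql'$, and
\[
  \biggl|\int_{S'}E_i\circ H_i^{-1}\biggr|
  \le\frac{\alpha_iql'+\beta_i}{q}\le\alpha_il'+\frac{2\beta_i}{A}.
\]
Summing over the pieces gives
\begin{equation}\label{eq-seg1}
  \biggl|\int_SE_i\circ H_i^{-1}\biggr|
  \le\Bigl(\alpha_i+\frac{2\beta_i}{\rho_i}\Bigr)l+\frac{4\beta_i}{A}.
\end{equation}

Next consider a full piece $S'$ starting at $z$. Along $S'$, the number
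$f(A(z+s\xi)_{c_{i+1}}/\rho_i)$ runs through $[0,1]$ at constant speed, while
$|s\xi|\le\rho_i/A$. Hence the mean values of $\bar\psi_i\circ H_i^{-1}$ and of
$\bar\psi_{i+1}$ over $S'$ both differ from $\bar\psi_{i+1}(z)$ by at most
$G\rho_i/A$. On the remaining pieces we use that $|R_i|\le G\rho_i$. Thus
\begin{equation}\label{eq-seg2}
  \biggl|\int_SR_i\biggr|\le\frac{2G\rho_i}{A}\,l+\frac{2G\rho_i^2}{A}.
\end{equation}

By \eqref{eq-seg1} and \eqref{eq-seg2}, we may take
\[
  \alpha_{i+1}=\alpha_i+\frac{2\beta_i}{\rho_i}+\frac{2G\rho_i}{A}
  \quad\text{and}\quad
  \beta_{i+1}=\frac{4\beta_i}{A}+\frac{2G\rho_i^2}{A}.
\]
Since $A\ge8L^4$ and $\rho_i=L^2\rho_{i+1}$, induction shows that
$\beta_i\le4L^4G\rho_i^2/A$. As $\sum_i\rho_i\le\frac98\rho_0$, it follows that
\[
  \alpha_i\le\frac{(8L^4+2)G}{A}\cdot\frac98\rho_0
  \le\frac{10L^4G\rho_0}{A}=:\alpha.
\]

Now let $P$ be a cube with side $\sigma$. It is a union of $i$-segments parallel
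to $e_{c_i}$, so Fubini's theorem gives
$|\int_PE_i\,dz|\le\alpha|P|+\beta_i\sigma^{m-1}$. As $i\to\infty$, we have
$\beta_i\to0$ and $\bar\psi_i\to K_j*\psi$ uniformly. The measures $\psi_i\,dz$
converge weakly to the image measure in the statement. This measure has a bounded
density $\tilde\psi$, because $\Phi_j$ is measure-preserving. Therefore
$|\int_P(\tilde\psi-K_j*\psi)\,dz|\le\alpha|P|$ for every cube $P$, and the lemma
follows by differentiation.
\end{proof}

Let $\sigma_k$ be the largest integer power of $2$ not exceeding
$\frac14\ell_{k+2m-1}$. A \emph{$k$-cube} is a cube with side $\sigma_k$, in any
position. Every $k$-cube has an obvious partition into $(k+N)$-cubes. We measure
oscillation by
\[
  \osc(w,P)=\min_{c\in\R}\int_P|w-c|\,dz.
\]

The next result says that a function which nearly factors through a cascade can
oscillate on a large scale only if it also oscillates on a much smaller one. It
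is essential that $C_0$ was chosen before $N$ and $A$.

\begin{prop}\label{prop-osc}
Let $P$ be a $k$-cube and let $\mathcal P$ be its partition into $(k+N)$-cubes.
Then for all continuous $v,w:\R^m\to\R$,
\[
  \osc(w,P)\le C_0\sum_{P'\in\mathcal P}\osc(w,P')
      +C_0\int_P|w-v\circ\Phi_{k+1}|\,dz.
\]
\end{prop}

\begin{proof}
Let $\Phi=\Phi_{k+1}$, $K=K_{k+1}$, $\rho=\ell_{k+1}$ and
$\rho'=\ell_{k+2m-1}$. The first $m$ terms in \eqref{eq-K} point in $m$ different
directions. Their sum is uniformly distributed in a box with longest side $\rho$
and shortest side $\rho'$. The sum of the remaining terms lies in
$[0,\rho'/8]^m$. Hence $K$ has density at least $\rho^{-m}$ on
$[\rho'/8,\rho']^m$. Write $P=z_0+[0,\sigma_k]^m$ and let
$P^*=z_0+[\rho'/2,\rho']^m$. As $\sigma_k\le\rho'/4$, we get
$K*\psi\ge\rho^{-m}$ on $P^*$ for every probability density $\psi$ supported
in~$P$.

Fix $P'\in\mathcal P$, with side $\sigma=\sigma_{k+N}$. Let $\psi$ be the
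multiple of $\dist(\,\cdot\,,\R^m\setminus P')$ with integral one. Then
\[
  \psi\le(m+1)\sigma^{-m}\quad\text{and}\quad
  \|\psi\|_{\Lip}=2(m+1)\sigma^{-m-1}.
\]
Since $\rho/\sigma\le8L^{N+2m}$, the choice of $A$ in \eqref{eq-constants} makes
the error in Lemma~\ref{lem-mix} at most $\frac12\rho^{-m}$. So the image of
$\psi\,dz$ under $\Phi$ has density at least $\frac12\rho^{-m}$ on $P^*$. As
$|P^*|=\rho^m(2L^{2m-2})^{-m}$, we conclude that
\begin{equation}\label{eq-minor}
  \fint_{P^*}\phi\,dz\le(C_0-1)\fint_{P'}\phi\circ\Phi\,dz
  \quad\text{for all continuous }\phi\ge0.
\end{equation}

Note that $P^*$ does not depend on $P'$. Let $c^*$ be the mean value of $v$ on
$P^*$, and let $c_{P'}$ be a constant realizing $\osc(w,P')$. Applying
\eqref{eq-minor} to $\phi=|v-c_{P'}|$ yields
\[
  |P'|\,|c^*-c_{P'}|
  \le(C_0-1)\biggl(\osc(w,P')+\int_{P'}|w-v\circ\Phi|\,dz\biggr).
\]
Since $\int_{P'}|w-c^*|\,dz\le\osc(w,P')+|P'|\,|c^*-c_{P'}|$, summing over
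$\mathcal P$ completes the proof.
\end{proof}

\section{The flow and the metric}\label{sect-metric}

We need cascades of every scale near every time, but the distortion seen at any
single scale must stay bounded. This is achieved by turning the shears on and off
with Cantor functions, so that a shear changes only when all the finer ones are
at rest.

An \emph{interval of level $k$} is an interval $[i\tau_k,(i+1)\tau_k]$ with
$i\in\Z$. It is \emph{even} or \emph{odd} according to the parity of $i$. The
three thirds of an even interval are even, odd, even, and those of an odd
interval are odd, even, odd. The middle third of an even interval is called
\emph{active}. Thus an interval is active if and only if $i\equiv1\pmod6$.

Let $\kappa:[0,1]\to[0,1]$ be the Cantor function and let
$b=2\min\{\kappa,1-\kappa\}$. Then $b$ is continuous, $b(0)=b(1)=0$,
$b(\frac12)=1$ and $b(1-s)=b(s)$. Moreover, $b$ is constant on each gap of the
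Cantor set. Let $a:\R\to[0,1]$ be the $6$-periodic function given by
$a(s)=b(s-1)$ on $[1,2]$ and $a=0$ on the rest of $[0,6]$. Put
$a_k(t)=a(3^kt)$. So $a_k$ is a copy of $b$ on each active interval of level
$k$, and vanishes on the other intervals of level $k$.

For $t$ in a bounded set, $a_j(t)=0$ for all sufficiently negative $j$. Hence
\[
  \Psi_t^k=h_k^{a_k(t)}\circ h_{k-1}^{a_{k-1}(t)}\circ
           h_{k-2}^{a_{k-2}(t)}\circ\cdots
\]
is a finite composition. It is a measure-preserving homeomorphism of $\R^m$ which
depends continuously on $t$. By \eqref{eq-scales}, the limit
$\Psi_t=\lim_{j\to\infty}\Psi_t^j$ exists uniformly, and
\begin{equation}\label{eq-tail}
  |\Psi_t^j-\Psi_t^k|\le\tfrac12\ell_k\quad\text{for }j\ge k,\qquad
  |\Psi_t-\Psi_t^k|\le\tfrac12\ell_k.
\end{equation}
The \emph{flow}
\[
  \Ga:\R\times\R^m\to\R\times\R^m,\qquad\Ga(t,\zeta)=(t,\Psi_t(\zeta)),
\]
is continuous and preserves the Lebesgue measure. We also use the transition maps
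$T^k_{s,t}=\Psi_s^k\circ(\Psi_t^k)^{-1}$ and the constant $\Lambda=(1+A)^2$.

\begin{lem}\label{lem-time}
\begin{enumerate}
\item[\textup{(a)}] If $I$ is an even interval of level $k$, then $\Psi^k_t$ is
the same map $F_I$ for all $t\in I$, and $F_{I'}=F_I$ for both outer thirds $I'$
of $I$. We have $\Psi_t=F_I$ at the endpoints of $I$ and
$\Psi_t=\Phi_{k+1}\circ F_I$ at its midpoint. If $t,t^*\in I$ are symmetric about
the midpoint, then $\Psi_t=\Psi_{t^*}$.
\item[\textup{(b)}] If $|s-t|\le\tau_k$, then $T^k_{s,t}$ is $\Lambda$-Lipschitz
and $|T^j_{s,t}-T^k_{s,t}|\le\Lambda\ell_k$ for all $j\ge k$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $j\le k$ and let $J\supset I$ be of level $j$. If $J$ is not active, then
$a_j=0$ on $I$. If $J$ is active, let $I''$ be the largest even interval with
$I\subset I''\subset J$. It is reached from $J$ by passing to an outer third a
number of times and then to a middle third. So it is the closure of a gap of the
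Cantor set built on $J$, and $a_j$ is constant on it. This shows that $\Psi_t^k$
is constant on $I$. The outer thirds of $I$ are even and $a_{k+1}$ vanishes on
them, so $F_{I'}=F_I$.

If $t$ is an endpoint of $I$, then $a_j(t)=0$ for all $j>k$, since $a$ vanishes
on $\Z$. If $t$ is the midpoint, then $3^jt\equiv\frac32\pmod6$ when $j-k$ is
positive and odd, and $3^jt\equiv\frac92\pmod6$ when $j-k$ is positive and even.
Thus $a_j(t)$ equals $1$ and $0$, respectively. For symmetric points and $j>k$ we
have $3^jt+3^jt^*\equiv3\pmod6$. Since $a(3-s)=a(s)$, this gives
$a_j(t)=a_j(t^*)$.

(b) Assume first that $s$ and $t$ lie in the same interval $I$ of level $k$. If
$I$ is even, or is not contained in any even interval, then $T^k_{s,t}$ is the
identity. Otherwise let $J$ be the smallest even interval containing $I$, and let
its level be $i-1$. The intervals of levels $i+1,\dots,k$ containing $I$ are
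thirds of odd intervals, so they are not active. Hence
$\Psi^k_t=h_i^{a_i(t)}\circ F_J$ for $t\in I$, and
$T^k_{s,t}=h_i^{a_i(s)-a_i(t)}$ is $(1+A)$-Lipschitz. In general $s$ and $t$ lie
in the same or in adjacent intervals, so $T^k_{s,t}$ is $\Lambda$-Lipschitz.

Given $z$, let $\zeta=(\Psi^j_t)^{-1}(z)$. By \eqref{eq-tail}, we have
$|\Psi^k_t(\zeta)-z|\le\frac12\ell_k$ and therefore
\[
  |T^j_{s,t}(z)-T^k_{s,t}(z)|
  \le|\Psi^j_s(\zeta)-\Psi^k_s(\zeta)|+|\Psi^k_s(\zeta)-T^k_{s,t}(z)|
  \le\tfrac12(1+\Lambda)\ell_k\le\Lambda\ell_k.\qedhere
\]
\end{proof}

\begin{deff}
Two points $(t,z)$ and $(s,w)$ in $\R^n=\R\times\R^m$ are \emph{$k$-close} if
$|s-t|\le\tau_k$ and there is $\zeta\in\R^m$ such that
\[
  |z-\Psi_t^k(\zeta)|\le\ell_k\quad\text{and}\quad
  |w-\Psi_s^k(\zeta)|\le\ell_k.
\]
A \emph{chain} is a finite sequence $x_0,\dots,x_l$ together with integers $k_i$
such that $x_{i-1}$ and $x_i$ are $k_i$-close. Its \emph{cost} is
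$\sum_i\tau_{k_i}$. We let $d(x,y)$ be the infimum of the costs of all chains
from $x$ to $y$.
\end{deff}

Any two points are $k$-close for sufficiently negative $k$, so $d$ is a finite
pseudometric. Clearly $d((t,z),(s,w))\ge|s-t|$. By \eqref{eq-tail}, the points
$\Ga(s,\zeta)$ and $\Ga(t,\zeta)$ are $k$-close whenever $|s-t|\le\tau_k$.
Subdividing the time interval and letting $k\to\infty$ shows that
\begin{equation}\label{eq-speed}
  d(\Ga(s,\zeta),\Ga(t,\zeta))=|s-t|\quad\text{for all }s,t\in\R.
\end{equation}

For $x=(t,z)$ and $R\ge1$, define the \emph{tube}
\[
  V_k(x,R)=\{(s,w):|s-t|\le\tau_k\text{ and }|w-T^k_{s,t}(z)|\le R\ell_k\}.
\]
The following result shows that chains of small steps create no shortcuts. This
is where $L>3$, that is $Q>n$, is really used.

\begin{prop}\label{prop-tube}
There is $D=D(n,Q)\ge1$ such that for all $x\in\R^n$ and $k\in\Z$,
\[
  V_k(x,1)\subset B(x,2\tau_k)\quad\text{and}\quad
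  B(x,\tau_k)\subset V_k(x,D).
\]
\end{prop}

\begin{proof}
Every point in $V_k(x,1)$ is $k$-close to $x=(t,z)$, as is seen by taking
$\zeta=(\Psi^k_t)^{-1}(z)$. This gives the first inclusion.

For the second one, call $\delta_k=|w-T^k_{s,t}(z)|$ the \emph{$k$-deviation} of
a chain from $(t,z)$ to $(s,w)$. Consider chains of cost at most $\tau_k$. All
the times in such a chain are within $\tau_k$ of each other. Since
$T^k_{s,t}=T^k_{s,s'}\circ T^k_{s',t}$, Lemma~\ref{lem-time}(b) shows that if the
chain is split into consecutive blocks, then
\begin{equation}\label{eq-blocks}
  \delta_k(\text{chain})\le\Lambda\sum_{\text{blocks}}\delta_k(\text{block}).
\end{equation}
The same lemma shows that $\delta_k\le\delta_j+\Lambda\ell_k$ for each block and
each $j\ge k$. A single step of cost $\tau_j\le\tau_k$ has
$\delta_j\le(1+\Lambda)\ell_j$, and hence $\delta_k\le3\Lambda\ell_k$.

Let $D_l$ be the supremum of $\delta_k/\ell_k$ over all $k$ and all chains with
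at most $l$ steps and cost at most $\tau_k$. By the above,
$D_l\le3\Lambda^2l<\infty$. As $L>3$, we can choose a positive integer $p$ with
$3^{p+1}\Lambda L^{-p}\le\frac12$. Split such a chain greedily into blocks, each
of which is either a single step of cost greater than $\tau_{k+p}$ or a maximal
run of steps with total cost at most $\tau_{k+p}$. Two consecutive blocks
together cost more than $\tau_{k+p}$, so there are at most $3^{p+1}$ blocks. Each
of them has $\delta_k\le D_l\ell_{k+p}+3\Lambda\ell_k$. By \eqref{eq-blocks},
\[
  D_l\le3^{p+1}\Lambda(D_lL^{-p}+3\Lambda)\le\tfrac12D_l+3^{p+2}\Lambda^2.
\]
Thus $D_l\le D:=2\cdot3^{p+2}\Lambda^2$ for all $l$.
\end{proof}

\begin{cor}\label{cor-metric}
The function $d$ is a proper metric on $\R^n$ which induces the Euclidean
topology. The Lebesgue measure is Ahlfors $Q$-regular on $\R^n$ and on the
half-space $\R^n_+=[0,\infty)\times\R^m$. Every ball in $\R^n$ is contractible
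within a fixed dilate of itself. Moreover,
\begin{equation}\label{eq-snow}
  d((t,z),(t,w))\simeq|z-w|^{m/(Q-1)}.
\end{equation}
\end{cor}

\begin{proof}
Since $T^k_{t,t}$ is the identity, \eqref{eq-snow} follows from
Proposition~\ref{prop-tube}. Together with $d\ge|s-t|$, it shows that $d$ is a
metric.

The map $s\mapsto T^k_{s,t}(z)$ is continuous and equals $z$ at $s=t$. So
$V_k(x,R)$ is a Euclidean neighbourhood of $x$, homeomorphic to a closed cube.
Hence Euclidean convergence implies convergence with respect to $d$. Conversely,
if $d((s_i,w_i),(t,z))\to0$, then $s_i\to t$ and
$\limsup_i|w_i-z|\le D\ell_k$ for every $k$. The topologies therefore agree, and
$d$ is proper since the tubes are compact.

By \eqref{eq-snow} and Proposition~\ref{prop-tube}, $V_k(x,D)$ is contained in a
ball centred at $x$ with radius $\lesssim\tau_k$. This gives the contractibility.
Finally, $|V_k(x,R)|=2(2R)^m\tau_k^Q$ by \eqref{eq-scales}, and at least half of
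this measure lies in $\R^n_+$ if $x\in\R^n_+$.
\end{proof}

\section{The Poincar\'e inequality and differentiability}\label{sect-PI}

\emph{In this section, $X$ is either $\R^n$ or $\R^n_+$, equipped with the metric
$d$ and the Lebesgue measure.}

\medskip

Let $u$ be Lipschitz on $X$ and put $U=u\circ\Ga$. By \eqref{eq-speed}, the
continuous function $U$ is Lipschitz in $t$, and
\begin{equation}\label{eq-dtU}
  |\partial_tU|\le(\Lip u)\circ\Ga\quad\text{a.e.}
\end{equation}
We first show that the derivative along the flow controls the oscillation of $u$
across it.

\begin{lem}\label{lem-slice}
Let $I$ be an even interval of level $k$ with $I\times\R^m\subset X$, let $t_0$
be its left endpoint, and let $P$ be a $k$-cube. Then
\[
  \osc(u(t_0,\cdot\,),P)\le4C_0\int_{I\times F_I^{-1}(P)}|\partial_tU|\,dt\,d\zeta.
\]
\end{lem}

\begin{proof}
Let $F=F_I$ and $w_t=U(t,F^{-1}(\,\cdot\,))$. For intervals $J\subset I$, put
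\[
  \nu(J)=\int_{J\times F^{-1}(P)}|\partial_tU|\,dt\,d\zeta.
\]
As $F$ is measure-preserving,
\begin{equation}\label{eq-nu}
  \int_P|w_s-w_t|\,dz\le\nu(J)\quad\text{for }s,t\in J.
\end{equation}

Passing $N$ times to an outer third produces $2^N$ pairwise disjoint even
subintervals. Choosing each time one with the smallest $\nu$, we obtain even
intervals $I=I_0\supset I_1\supset\cdots$ such that $I_i$ has level $k_i=k+iN$ and
\[
  \nu(I_i)\le2^{-iN}\nu(I).
\]
Let $t_i$ and $s_i$ be the left endpoint and the midpoint of $I_i$. By
Lemma~\ref{lem-time}(a), we have $F_{I_i}=F$ for all $i$, and thus
\[
  w_{t_i}=u(t_i,\cdot\,)\quad\text{and}\quad
  w_{s_i}=u(s_i,\cdot\,)\circ\Phi_{k_i+1}.
\]

Let $\mathcal P_i$ be the partition of $P$ into $k_i$-cubes, and let
$\omega_i=\sum_{P'\in\mathcal P_i}\osc(w_{t_i},P')$. Apply
Proposition~\ref{prop-osc} to each cube in $\mathcal P_i$, with $w=w_{t_i}$ and
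$v=u(s_i,\cdot\,)$. Using \eqref{eq-nu} twice, we get
\[
  \omega_i\le C_0\sum_{P'\in\mathcal P_{i+1}}\osc(w_{t_i},P')+C_0\nu(I_i)
  \le C_0\omega_{i+1}+2C_0\nu(I_i).
\]
Since $C_02^{-N}\le\frac12$, iteration gives
$\omega_0\le4C_0\nu(I)+C_0^i\omega_i$ for every $i$.

If $z$ and $z'$ belong to the same $k_i$-cube, then $(t_i,z)$ and $(t_i,z')$ are
$k_i$-close. Hence
\[
  C_0^i\omega_i\le2^{iN}3^{-iN}\tau_k|P|\,\|u\|_{\Lip}\to0,
  \quad\text{as }i\to\infty.\qedhere
\]
\end{proof}

\begin{thm}\label{thm-PI}
There is $\la=\la(n,Q)$ such that for all balls $B=B(x,r)$ in $X$ and all
Lipschitz $u$,
\begin{equation}\label{eq-PI-flow}
  \int_B|u-u_B|\,dx\lesssim r\int_{\Ga^{-1}(\la B)}|\partial_tU|\,dt\,d\zeta
  \le r\int_{\la B}\Lip u\,dx.
\end{equation}
In particular, $X$ supports a $1$-Poincar\'e inequality.
\end{thm}

\begin{proof}
Let $x=(t,z)$ and choose $k$ with $r\le\tau_k<3r$. Take an interval of level $k$
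containing $t$, inside $[0,\infty)$ if $t\ge0$. Let $I$ be this interval if it is
even, and its left neighbour otherwise. Then $I\times\R^m\subset X$. Let $t_0$ be
the left endpoint of $I$, and put $F=F_I$ and $z_0=T^k_{t_0,t}(z)$. Let
$J=[t-2\tau_k,t+\tau_k]$, intersected with $[0,\infty)$ if $X=\R^n_+$. Note that
$I\subset J$.

Assume that $\Ga(s,\zeta)\in B$. Then $s\in J$, and Proposition~\ref{prop-tube}
and \eqref{eq-tail} give
\[
  |\Psi_s^k(\zeta)-T^k_{s,t}(z)|\le(D+1)\ell_k.
\]
Applying the $\Lambda^3$-Lipschitz map $T^k_{t_0,s}$, we obtain
$|F(\zeta)-z_0|\le\Lambda^3(D+1)\ell_k$. Since $\sigma_k\simeq\ell_k$, there is an
integer $q=q(n,Q)$ such that the cube $R$ with centre $z_0$ and side $q\sigma_k$
satisfies
\[
  \Ga^{-1}(B)\subset W:=J\times F^{-1}(R).
\]

Conversely, let $(s,\zeta)\in W$. By \eqref{eq-speed}, the point $\Ga(s,\zeta)$
is within distance $3\tau_k$ of $\Ga(t_0,\zeta)=(t_0,F(\zeta))$. The latter point
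is joined to $(t_0,z_0)$ by $q$ steps of cost $\tau_k$, and $(t_0,z_0)$ is joined
to $x$ by two such steps. So $W\subset\Ga^{-1}(\la B)$ with $\la=3(q+5)$.

Consider the $k$-cubes in $R$ whose corners lie in the grid of mesh
$\frac12\sigma_k$ through the corners of $R$. There are boundedly many of them,
and any two are joined by a sequence in which consecutive cubes share half of
their volume. Comparing the optimal constants on overlapping cubes and using
Lemma~\ref{lem-slice}, we find $c\in\R$ such that
\[
  \int_R|u(t_0,\cdot\,)-c|\,dz\lesssim\int_W|\partial_tU|\,dt\,d\zeta.
\]
The left-hand side equals $\int_{F^{-1}(R)}|U(t_0,\cdot\,)-c|\,d\zeta$. As $\Ga$
is measure-preserving,
\begin{align*}
  \int_B|u-c|\,dx&\le\int_W|U-c|\,dt\,d\zeta\\
  &\le|J|\biggl(\int_{F^{-1}(R)}|U(t_0,\cdot\,)-c|\,d\zeta
        +\int_W|\partial_tU|\,dt\,d\zeta\biggr)
  \lesssim r\int_W|\partial_tU|\,dt\,d\zeta.
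\end{align*}
This proves the first inequality in \eqref{eq-PI-flow}. The second one follows
from \eqref{eq-dtU}, and the last statement from Theorem~\ref{thm-known}(a).
\end{proof}

Many trajectories may pass through the same point. Nevertheless, the symmetry in
Lemma~\ref{lem-time}(a) forces a Lipschitz function to have the same derivative
along all of them.

\begin{prop}\label{prop-chart}
The function $\varphi(t,z)=t$ is a one-dimensional chart on $X$.
\end{prop}

\begin{proof}
The parity of $\lfloor3^kt\rfloor$ differs from that of
$\lfloor3^{k-1}t\rfloor$ exactly when the $k$th ternary digit of $t$ is $1$.
Hence a.e.\ $t$ lies in infinitely many even intervals of positive level, and is
neither an endpoint nor the midpoint of any of them. For such $t$, let
$t_1^*,t_2^*,\dots$ be the reflections of $t$ in the midpoints of these
intervals, ordered by level. Then $t\ne t_i^*\to t$ and $\Psi_{t_i^*}=\Psi_t$.

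For Lipschitz $u$, define the Borel function
\[
  Du(t,z)=\limsup_{i\to\infty}\frac{u(t_i^*,z)-u(t,z)}{t_i^*-t}.
\]
If $z=\Psi_t(\zeta)$, then the quotient is a difference quotient of
$U(\,\cdot\,,\zeta)$ at $t$. Thus $\partial_tU=Du\circ\Ga$ a.e., and in
particular $Du\in L^\infty$.

Let $x$ be a Lebesgue point of $Du$ with respect to $d$-balls, and put
$v=u-Du(x)\varphi$. Then $\partial_t(v\circ\Ga)=(Du-Du(x))\circ\Ga$ a.e. With
$B=B(x,r)$, the first inequality in \eqref{eq-PI-flow} gives
\[
  \fint_B|v-v_B|\,dy\lesssim r\fint_{\la B}|Du-Du(x)|\,dy=o(r),
  \quad\text{as }r\to0.
\]
If $|v-v_B|\ge\varepsilon r$ at some point of $\frac12B$, then
$|v-v_B|\ge\frac12\varepsilon r$ on a ball in $B$ with radius
$c\varepsilon r$, where $c>0$ depends only on $\|v\|_{\Lip}$. By Ahlfors
regularity, this is impossible for fixed $\varepsilon\in(0,1)$ and small $r$.
Hence $v(y)-v(x)=o(d(x,y))$, as required.

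The coefficient $Du(x)$ is unique whenever $x$ lies on a trajectory, by
\eqref{eq-speed}. This holds for a.e.\ $x$, since $\Ga$ is measure-preserving.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} for $M=\R^n$]
Combine Corollary~\ref{cor-metric}, Theorem~\ref{thm-PI} and
Proposition~\ref{prop-chart}, and replace $d$ by its inner metric using
Theorem~\ref{thm-known}(b).
\end{proof}

To glue half-spaces together, we also need an estimate at the boundary.

\begin{lem}\label{lem-bdy}
Let $B=B((0,z),r)$ be a ball in $\R^n_+$, and let $u$ be a Lipschitz function
vanishing on $B\cap(\{0\}\times\R^m)$. Then
\[
  \int_B|u|\,dx\lesssim r\int_{\la B}\Lip u\,dx.
\]
\end{lem}

\begin{proof}
Choose $k$ with $2\tau_k<r\le6\tau_k$ and let
$W=[0,\tau_k]\times\{\zeta:|\zeta-z|\le\ell_k\}$. Since $\Psi_0$ is the identity,
we have $\Ga(W)\subset B$ and $U(0,\zeta)=0$ for $(0,\zeta)\in W$. Therefore
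\[
  |W|\,|u_B|\le\int_W(|U|+|U-u_B|)\,dt\,d\zeta
  \le\tau_k\int_B\Lip u\,dx+\int_B|u-u_B|\,dx.
\]
As $|W|\simeq|B|$, the lemma follows from Theorem~\ref{thm-PI}.
\end{proof}

\section{Closed manifolds}\label{sect-closed}

We first turn the half-space into a simplex. Let $Y=\R^n_+\cup\{\infty\}$ be
equipped with the metric $\dhat$ and the measure $\muhat$ from
Theorem~\ref{thm-known}(c), with $o=(0,0)$. By Theorem~\ref{thm-known}(b), we may
assume that $\dhat$ is geodesic. Thus $Y$ is a closed topological $n$-ball which
is Ahlfors $Q$-regular and supports a $1$-Poincar\'e inequality. Its boundary
$\partial Y$ has measure zero.

With the usual chordal metric, $\R^n_+\cup\{\infty\}$ is a closed hemisphere. We
identify it with the standard $n$-simplex by a homeomorphism which is
bi-Lipschitz for the chordal metric, and can then speak of the \emph{facets} of
$Y$. By \eqref{eq-sph} and \eqref{eq-snow}, the restriction of $\dhat$ to
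$\partial Y$ is comparable to the chordal metric raised to the power $m/(Q-1)$.

\begin{lem}\label{lem-facet}
There is $\la=\la(n,Q)$ with the following property. If $B=B(y,r)$ is a ball in
$Y$ centred on a facet $E$, and $u$ is a Lipschitz function on $Y$ vanishing on
$E$, then
\[
  \int_B|u|\,d\muhat\lesssim r\int_{\la B}\Lip u\,d\muhat.
\]
\end{lem}

\begin{proof}
We may assume that $r\le2\diam Y$. By the above description of $\partial Y$, and
the geometry of a Euclidean simplex, there is a ball $B'=B(y',\rho)\subset B$ with
\[
  y'\in E,\quad\rho\simeq r,\quad B'\cap\partial Y\subset E
  \quad\text{and}\quad\dhat(y',\infty)\ge2\rho.
\]
By \eqref{eq-sph}, we have $\langle x\rangle\simeq\langle y'\rangle$ on $B'$. So
on $B'$, the metric $\dhat$ is comparable to $\theta d$ and $\muhat$ is
comparable to $\theta^Q$ times the Lebesgue measure, where
$\theta=\langle y'\rangle^{-2}$. Also by \eqref{eq-sph}, there is a $d$-ball
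$B''$ with centre $y'$ and radius $\simeq\rho/\theta$, whose dilate appearing in
Lemma~\ref{lem-bdy} is contained in $B'$. That lemma gives, after rescaling,
\[
  \int_{B''}|u|\,d\muhat\lesssim r\int_{B}\Lip u\,d\muhat.
\]
Since $\muhat(B'')\simeq\muhat(B)$, we get
$\muhat(B)|u_B|\lesssim\int_{B''}|u|\,d\muhat+\int_B|u-u_B|\,d\muhat$. The
Poincar\'e inequality on $Y$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main} for closed $M$]
Take the barycentric subdivision of a smooth triangulation of $M$, and call its
$n$-simplices \emph{chambers}. Number the vertices of the simplex $Y$ by
$0,\dots,n$. Let $\pi:M\to Y$ be the simplicial map which takes the barycentre of
each $i$-dimensional simplex of the original triangulation to the vertex $i$. It
maps every chamber homeomorphically onto $Y$. Since $M$ is a manifold, any two
chambers containing a point $x$ are joined by a sequence of chambers in which
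consecutive ones share a facet containing $x$.

Let $d_M(x,x')$ be the infimum of the $\dhat$-lengths of $\pi\circ\gamma$, taken
over all paths $\gamma$ from $x$ to $x'$ in $M$. Then $\pi$ is $1$-Lipschitz and
is an isometry on each chamber. Let $S$ be the union of the chambers containing
$x$. A path from $x$ which leaves $S$ passes through the compact set
$\partial S$, and $\pi(x)\notin\pi(\partial S)$. Hence all sufficiently small
balls centred at $x$ lie in $S$, where $d_M(x,\cdot\,)=\dhat(\pi(x),\pi(\,\cdot\,))$.
It follows that $d_M$ is a metric inducing the topology of $M$. It is a length
metric on a compact space, and thus geodesic.

Let $\mu$ be the sum of the copies of $\muhat$ on the chambers. Consider a ball
$B=B(x,r)$ in $M$ and the ball $B_0=B(\pi(x),r)$ in $Y$. Then $\pi(B)\subset B_0$,
and $B$ contains the copy of $B_0$ in any chamber containing $x$. As there are
finitely many chambers, $\mu(B)\simeq\muhat(B_0)$. This proves (a).

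To prove (b), let $u$ be Lipschitz on $M$. For each chamber $C$, let
$u^C=u\circ(\pi|_C)^{-1}$. Let $\la$ be a dilation constant which works both in
the Poincar\'e inequality on $Y$ and in Lemma~\ref{lem-facet}, and put
\[
  G=r\int_{(2\la+3)B}\Lip u\,d\mu.
\]
If $C$ meets $B$, then the copy of $(2\la+1)B_0$ in $C$ is contained in
$(2\la+3)B$. Therefore
\begin{equation}\label{eq-chamber}
  \int_{B_0}|u^C-(u^C)_{B_0}|\,d\muhat\lesssim G.
\end{equation}
If $C$ and $C'$ share a facet containing a point $x'\in B$, then $u^C-u^{C'}$
vanishes on a facet of $Y$ containing $\pi(x')\in B_0$. Lemma~\ref{lem-facet},
applied to $B(\pi(x'),2r)\supset B_0$, yields
\begin{equation}\label{eq-adjacent}
  \muhat(B_0)\,|(u^C)_{B_0}-(u^{C'})_{B_0}|\lesssim G.
\end{equation}
The ball $B$ is connected. So any two chambers meeting $B$ are joined by a
sequence of distinct chambers in which consecutive ones share a facet meeting
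$B$. Combining \eqref{eq-chamber} and \eqref{eq-adjacent}, we obtain
$\int_B|u-u_B|\,d\mu\lesssim G$. Now (b) follows from
Theorem~\ref{thm-known}(a).

Finally, the interiors of the chambers have full measure. Each of them is locally
bi-Lipschitz equivalent to the open half-space in $(\R^n,d)$, with locally
comparable measures. Hence (c) follows from Proposition~\ref{prop-chart}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-spheres}]
The Hausdorff dimension is at least the topological dimension, so $Q\ge n$ is
necessary. For $n=2$, it is necessary that $Q=2$, by
Bonk--Kleiner~\cite[Theorem~1.2]{BK}. Conversely, the round metric will do when
$Q=n$. When $Q>n\ge3$, use Theorems~\ref{thm-main} and~\ref{thm-known}(b).
\end{proof}

By Tyson~\cite{Tyson}, an Ahlfors $Q$-regular $Q$-Loewner space is not
quasisymmetric to any Ahlfors regular space of smaller dimension. The metrics in
Theorem~\ref{thm-main} therefore represent, for different $Q$, different
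quasisymmetry classes. So every closed connected smooth manifold of dimension at
least three carries a continuum of inequivalent Loewner structures.

Our examples are extreme in having only one horizontal direction, whereas the
Heisenberg group has $n=3$, $Q=4$ and analytic dimension two. We do not know the
full range of possibilities in between.

\begin{openprob}
For which triples $(n,Q,k)$ is there an Ahlfors $Q$-regular $n$-manifold which
supports a $1$-Poincar\'e inequality and has analytic dimension $k$? In
particular, does $k=n$ imply that $Q=n$?
\end{openprob}

\end{document}
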